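\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[Soliton resolution for stochastic NLS]{Soliton resolution for the one-dimensional stochastic cubic NLS with a large multiplicative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove almost sure soliton resolution for the focusing cubic Schr\"odinger equation on the line, driven by a conservative multiplicative noise which is compactly supported in space, has arbitrary size, and does not decay in time. Every $H^1$ solution decomposes into solitons and clusters of solitons, up to a remainder tending to zero uniformly. We also obtain a uniform energy bound and a global-in-time local smoothing estimate. The same argument gives soliton resolution for the deterministic equation with arbitrary $H^1$ data. The proof combines It\^o calculus for the Jost solutions with subharmonic estimates for the Lax pair outside the support of the noise.
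\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The model and statement of main results}

We determine the long time behavior of all finite energy solutions of
\begin{equation}\label{eq:snls}
i\,du+(u_{xx}+2|u|^2u)\,dt=Vu\circ dB_t,\qquad u(0)=u_0\in H^1(\R).
\end{equation}
The function $V\in C_c^\infty(\R)$ is real and independent of time, $B$ is a standard Brownian motion, and the product is Stratonovich. In It\^o form the right side is $Vu\,dB_t-\frac i2V^2u\,dt$. For $V=0$ one has the integrable equation
\begin{equation}\label{eq:nls}
iu_t+u_{xx}+2|u|^2u=0.
\end{equation}
The noise preserves the mass, but not the momentum, the energy or the scattering data.

For $q\in L^2(\R)$, let $\Lambda(q)$ be the family of eigenvalues in the upper half-plane $\C_+$ of the Zakharov--Shabat operator
\[
\mathcal L_q=i\begin{pmatrix}\partial_x&-q\\-\bar q&-\partial_x\end{pmatrix}.
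\]
They are the zeros of a holomorphic function $a_q$, recalled in Section~\ref{sec:prelim}, and we count them with multiplicity. One always has $4\sum_{\lambda\in\Lambda(q)}\im\lambda\le\|q\|_2^2$. When equality holds, $q$ is a \emph{multisoliton}. A \emph{cluster of velocity $v$} is a nonzero multisoliton all of whose eigenvalues have real part $-v/4$.

A cluster with the single eigenvalue $\xi+i\eta$ is the soliton
\[
2\eta\, e^{i\gamma-2i\xi x}\sech\big(2\eta(x-x_*)\big).
\]
Clusters with several simple eigenvalues are the classical breathers. A cluster with infinitely many eigenvalues is a uniform limit of finite ones (Lemma~\ref{lem:darboux}).

\begin{definition}\label{def:res}
A function $u\in C([0,\infty);H^1)$ \emph{resolves into solitons with spectrum $\Lambda$} if every sequence $t_n\to\infty$ has a subsequence along which
\begin{equation}\label{eq:res}
u(t_n)=\sum_i Q_i(\cdot-x_n^i)+r_n,\qquad \|r_n\|_{L^\infty(\R)}\to0.
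\end{equation}
Here the $Q_i$ are at most countably many clusters, and the families $\Lambda(Q_i)$ partition $\Lambda$. Moreover $|x_n^i-x_n^j|\to\infty$ for $i\ne j$, and $x_n^i/t_n$ tends to the velocity of $Q_i$.
\end{definition}

The spectrum $\Lambda$ is not allowed to depend on the sequence. It may be empty.

\begin{theorem}\label{thm:main}
Let $V\in C_c^\infty(\R)$ be real and not identically zero, and let $u_0\in H^1(\R)$. For every $R>0$ the solution of \eqref{eq:snls} satisfies
\begin{equation}\label{eq:main}
\E\sup_{t\ge0}\|u(t)\|_{H^1}^2+\E\int_0^\infty\|u(t)\|_{H^1(-R,R)}^2\,dt\le C(V,R,\|u_0\|_{H^1}).
\end{equation}
Almost surely, $a_{u(t)}$ converges locally uniformly in $\C_+$ to a function $a_\infty\not\equiv0$, and $u$ resolves into solitons whose spectrum $\Lambda$ is the family of zeros of $a_\infty$. In \eqref{eq:res} one has $|x_n^i|\to\infty$ for each $i$, and each cluster of nonzero velocity has simple eigenvalues.
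\end{theorem}

\begin{remark}
Suppose the points $\xi_j+i\eta_j$ of $\Lambda$ have distinct real parts. Then the conclusion takes the familiar form
\[
\Big\|u(t)-\sum_j2\eta_je^{i\gamma_j(t)-2i\xi_jx}\sech\big(2\eta_j(x-x_j(t))\big)\Big\|_{L_x^\infty}\to0,
\qquad \frac{x_j(t)}t\to-4\xi_j ,
\]
for suitable $\gamma_j(t)$ and $x_j(t)$. Solitons can survive the noise; see Remark~\ref{rem:survive}.
\end{remark}

\begin{remark}
The bound on the time integral in \eqref{eq:main} is produced by the noise. For $V=0$ it fails for a standing soliton. In one dimension it fails even for the free linear equation.
\end{remark}

The pathwise part of the proof also applies without noise.

\begin{theorem}\label{thm:det}
For every $u_0\in H^1(\R)$, the solution of \eqref{eq:nls} resolves into solitons with spectrum $\Lambda(u_0)$. Every cluster in \eqref{eq:res} has simple eigenvalues.
\end{theorem}

\begin{remark}
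The proof uses the compact support of $V$ and the integrability of \eqref{eq:nls}. We describe the radiation only through its uniform decay. We do not decide whether $\Lambda$ is almost surely finite, or whether its points almost surely have distinct real parts.
\end{remark}

\subsection{Background and motivation}

The Cauchy theory for NLS with multiplicative noise goes back to de Bouard and Debussche \cite{dBD99,dBD03}; see also \cite{BRZ}. Results on long time behavior usually assume that the noise fades. Herr, R\"ockner and Zhang \cite{HRZ} proved scattering when the noise has finite quadratic variation on $[0,\infty)$, and the recent work \cite{LXYZ} makes a similar assumption. Fan and Zhao \cite{FZ} allowed an arbitrarily slow power decay in time.

The starting point of this paper is the work of Fan, Xu and Zhao \cite{FXZ}. They removed the time decay for the defocusing mass-critical equation in three dimensions, when the noise is small and localized. Their scattering proof rests on an $L^2_\omega L^2_t$ local smoothing bound, and \eqref{eq:main} plays the corresponding role here. For potentials driven by a Markov process see \cite{BS}, and for non-conservative noise see \cite{SZZ}.

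In these works the asymptotic state is a linear wave. For a focusing equation the corresponding question is soliton resolution; see the survey \cite{Tao}. R\"ockner, Su and Zhang \cite{RSZ} constructed particular multi-solitary waves for stochastic NLS with noise decaying in time. To our knowledge, Theorem~\ref{thm:main} is the first result which resolves every solution of a stochastic dispersive equation into solitons and radiation. It needs no smallness of the noise or of the data. It concerns a different equation from \cite{FXZ} and does not contain their theorem.

For \eqref{eq:nls}, the inverse scattering method of \cite{ZS} yields precise asymptotics for generic data in a weighted space; see Borghese, Jenkins and McLaughlin \cite{BJM}. Koch and Tataru \cite{KT2} proved the stability of multisolitons in unweighted spaces. We do not know a reference for Theorem~\ref{thm:det}, which assumes neither decay nor genericity. Deift and Zhou \cite{DZ} treated small non-integrable perturbations of the defocusing equation.

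\subsection{A brief discussion on the role of integrability}

We never solve an inverse scattering problem. The Lax pair is used in two other ways.

First, $a_u(iy)$ is bounded by one and is conserved by \eqref{eq:nls}. Its use as a conserved quantity at large $y$ is due to \cite{KT1,KVZ}; see also \cite{HKV}. We show that the noise gives it a drift comparable to $\|V'u\|_2^2$, up to errors which can be absorbed. A bounded process cannot drift forever, and this leads to \eqref{eq:main}.

Second, the equation is exactly integrable outside the support of $V$. There we use both halves of the Lax pair, as in the theory of boundary value problems \cite{FIS}, to show that every limit of translates of $u(t)$ is a cluster. This statement is in the spirit of Remling's theorem on reflectionless right limits \cite{Rem}, although the proof is different. The delicate case is a point mass of spectrum on the real axis; compare the rogue waves of infinite order in \cite{BLM}. At nonzero velocity we exclude it by a Wronskian elimination of the kind familiar from Pad\'e approximation. At zero velocity we exclude it by \eqref{eq:main}.

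\subsection{Notations}

The spectral parameter is $\lambda=k+iy$. We write $M$ for an upper bound on the mass $\|u(t)\|_2^2$, and fix $L$ with $\operatorname{supp}V\subset(-L,L)$. The standard basis of $\C^2$ is $e_1,e_2$, and matrices carry the operator norm. The adjugate of a $2\times2$ matrix $A$ is $\adj A$; it has the same norm as $A$. For a functional $F$, we write $\partial_s^jF$ for the $j$-th derivative of $F(e^{-isV}u)$ at $s=0$.

\subsection{Structure of the paper}

Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:overview} reduces both theorems to \eqref{eq:main} and a rigidity statement. The bound \eqref{eq:main} is proved in Section~\ref{sec:stoch}. Section~\ref{sec:ext} studies the Lax pair away from the noise, and Section~\ref{sec:profiles} proves the rigidity statement.

\section{Preliminaries}\label{sec:prelim}

\subsection{Well-posedness and It\^o's formula}

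By \cite{dBD03}, equation \eqref{eq:snls} has a unique global solution with paths in $C([0,\infty);H^1)$. The mass is conserved, and $\E\sup_{t\le T}\|u\|_{H^1}^2<\infty$ for finite $T$. Since $H^1(\R)\subset L^\infty$, the usual product estimates show that higher Sobolev regularity persists. They also show that the solution depends continuously on $u_0$, in probability in $C([0,T];H^1)$.

For a smooth solution and a smooth functional $F$, It\^o's formula reads
\begin{equation}\label{eq:ito}
dF(u)=\big(\dot F+\tfrac12\partial_s^2F\big)\,dt+\partial_sF\,dB_t ,
\end{equation}
where $\dot F$ is the derivative of $F$ along the flow of \eqref{eq:nls}.

\subsection{Jost solutions}

This material is standard; see \cite{KT1}. Fix $q\in L^2(\R)$ and $\lambda\in\C_+$. Let $A(x,x')=A_q(x,x';\lambda)$ be the solution operator, from $x'$ to $x$, of
\begin{equation}\label{eq:zs}
F_1'=qF_2,\qquad F_2'=2i\lambda F_2-\bar qF_1 .
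\end{equation}
Since $(|F|^2)'=-4y|F_2|^2$, we have $\|A(x,x')\|\le1$ for $x\ge x'$. Duhamel's formula gives
\begin{equation}\label{eq:duh}
\begin{aligned}
A_{12}(x,x')&=\int_{x'}^xe^{2i\lambda(r-x')}q(r)A_{11}(x,r)\,dr,\\
A_{21}(x,x')&=-\int_{x'}^xe^{2i\lambda(x-r)}\bar q(r)A_{11}(r,x')\,dr,\\
A_{22}(x,x')&=e^{2i\lambda(x-x')}-\int_{x'}^xe^{2i\lambda(x-r)}\bar q(r)A_{12}(r,x')\,dr .
\end{aligned}
\end{equation}
Put $\tilde q=e^{-2y|\cdot|}*|q|$. This function vanishes at infinity, and $\|\tilde q\|_2\le\|q\|_2/y$. For $x\ge x'$,
\begin{equation}\label{eq:entries}
|A_{12}|\le\tilde q(x'),\qquad |A_{21}|\le\tilde q(x),\qquad |A_{22}-e^{2i\lambda(x-x')}|\le\tilde q(x)\tilde q(x').
\end{equation}
The derivatives $\partial_xA_{11}=qA_{21}$ and $\partial_{x'}A_{11}=\bar qA_{12}$ are therefore integrable, and we may define
\[
f(x)=A(x,-\infty)e_1,\qquad g(x)=\adj A(\infty,x)\,e_2,\qquad a=A_{11}(\infty,-\infty)=\det(f,g).
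\]
We add the subscript $q$ when needed. These functions are holomorphic in $\lambda\in\C_+$. Both $e^{-i\lambda x}f$ and $e^{i\lambda x}g$ solve $\mathcal L_q\Psi=\lambda\Psi$, with $f(-\infty)=e_1$ and $g(+\infty)=e_2$. We have
\begin{gather}
|f|,|g|\le1,\qquad |a|\le|f||g|,\qquad |f_1-1|,\ |g_2-1|,\ |a-1|\le\|q\|_2^2/y,\label{eq:jost}\\
f(x)=A(x,x')f(x'),\qquad g(x')=\adj A(x,x')\,g(x),\label{eq:move}\\
A(R,-R)\to a\,e_1e_1^T\quad\text{as }R\to\infty.\label{eq:rankone}
\end{gather}
Since $A(x,x')e_2\to0$ as $x'\to-\infty$, every solution of \eqref{eq:zs} bounded on $\R$ is a multiple of $f$. The same holds for $g$ and its equation. The reflection $x\mapsto-x$, $\lambda\mapsto-\bar\lambda$ exchanges $(f_1,f_2)$ with $(\bar g_2,\bar g_1)$, and $a$ with $\bar a$.

The zeros $\lambda_j$ of $a$ are the eigenvalues of $\mathcal L_q$. As $\mathcal L_0$ is self-adjoint,
\begin{equation}\label{eq:nozero}
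\im\lambda_j\le\|q\|_\infty .
\end{equation}
From $a-1=\int qf_2$ and \eqref{eq:duh} we get $2y(1-a(iy))\to\|q\|_2^2$ as $y\to\infty$. The canonical factorization of bounded holomorphic functions \cite{Gar} then gives a measure $\mu_q\ge0$ on $\R$ with
\begin{equation}\label{eq:trace}
\begin{aligned}
-\log|a(\lambda)|&=\frac12\sum_j\log\Big(1+\frac{4y\im\lambda_j}{|\lambda-\lambda_j|^2}\Big)+\frac12\int\frac{y\,d\mu_q(r)}{|\lambda-r|^2},\\
\|q\|_2^2&=4\sum_j\im\lambda_j+\mu_q(\R).
\end{aligned}
\end{equation}
Thus $q$ is a multisoliton exactly when $\mu_q=0$.

Let $\Delta$ be a disc of centre $k_0+iy_0$ and radius $cy_0$, with $c\le\frac12$. The $j$-th logarithm in \eqref{eq:trace} has normalized $L^3(\Delta)$ norm at most $C_c\im\lambda_j/y_0$. The Poisson kernel is at most $2/y_0$ on $\Delta$. By Minkowski's inequality,
\begin{equation}\label{eq:L3}
\frac1{|\Delta|}\int_\Delta\big|\log|a|\big|^3\le C_c\big(\|q\|_2^2/y_0\big)^3 .
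\end{equation}

\subsection{Multisolitons}

\begin{lemma}\label{lem:darboux}
Let $Q$ be a multisoliton with eigenvalues $\lambda_1,\lambda_2,\dots$ For each $N\ge0$ there is a multisoliton $Q^N$, with eigenvalues among $\lambda_1,\dots,\lambda_N$, such that $\|Q-Q^N\|_\infty\le2\sum_{j>N}\im\lambda_j$. In particular $\|Q\|_\infty\le\frac12\|Q\|_2^2$.
\end{lemma}

\begin{proof}
We recall the classical Darboux transformation; see \cite{KT2}. Let $\lambda_*\in\Lambda(q)$, and let $\Pi(x)$ be the orthogonal projection of $\C^2$ onto the value of an eigenfunction at $x$. Put $b=(\lambda-\lambda_*)/(\lambda-\bar\lambda_*)$. The matrix $D=1-\Pi+b\Pi$ maps solutions of $\mathcal L_q\Psi=\lambda\Psi$ to solutions for the potential $\hat q=q+4\im\lambda_*\,\Pi_{12}$.

We have $|\hat q-q|\le2\im\lambda_*$, and $\hat q\in L^2$ by \eqref{eq:entries}. Since $\Pi(-\infty)=e_1e_1^T$ and $\Pi(+\infty)=e_2e_2^T$, the Jost solutions of $\hat q$ are $Df/b$ and $Dg/b$. Hence $a_{\hat q}=a_q/b$.

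Remove $\lambda_{N+1},\lambda_{N+2},\dots$ from $Q$ in turn. The resulting potentials $Q_m$ are bounded in $L^2$. They converge uniformly to some $Q^N$ at the stated distance from $Q$. Pass to the limit in $|a_{Q_m}|\le\|A_{Q_m}(R,-R)\|$ and use \eqref{eq:rankone}. This gives
\[
\prod_{j\le N}\Big|\frac{\lambda-\lambda_j}{\lambda-\bar\lambda_j}\Big|\le|a_{Q^N}(\lambda)|,
\]
and \eqref{eq:trace} concludes the proof. For $N=0$ we get $Q^0=0$.
\end{proof}

The proof also shows that a multisoliton with $N$ eigenvalues is $N$ Darboux transformations away from zero. It is therefore a classical $N$-soliton.

\subsection{The Lax pair}

Equation \eqref{eq:nls} is the condition $\mathsf X_t-\mathsf T_x+[\mathsf X,\mathsf T]=0$ for the system $\Psi_x=\mathsf X\Psi$, $\Psi_t=\mathsf T\Psi$, where
\[
\mathsf X=\begin{pmatrix}-i\lambda&u\\-\bar u&i\lambda\end{pmatrix},\qquad
\mathsf T=\begin{pmatrix}-2i\lambda^2+i|u|^2&2\lambda u+iu_x\\-2\lambda\bar u+i\bar u_x&2i\lambda^2-i|u|^2\end{pmatrix}.
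\]
For $P=(x,t)$ put $\theta(P)=\lambda x+2\lambda^2t$, so that $\im\theta=y(x+4kt)$. Write $f(P)$ and $g(P)$ for the Jost solutions of $u(t)$ at $x$.

\begin{lemma}\label{lem:lax}
Let $u\in C([0,\infty);H^1)$ solve \eqref{eq:nls} for $x>L'$, where $L'\ge-\infty$. In this region the Lax pair has a path independent propagator $\Phi(P,P')$ from $P'$ to $P$. It is continuous, entire in $\lambda$, and has determinant one. It solves the $x$-equation on every horizontal line, and the $t$-equation for almost every $x$. We call such $x$ regular.

The propagator transports $e^{i\theta}g$. If $L'=-\infty$, it also transports $e^{-i\theta}f$, and $a_{u(t)}$ is constant in time.
\end{lemma}

\begin{proof}
Mollify $u$ in $x$. The result $u^\varepsilon$ solves \eqref{eq:nls} up to an error which tends to zero locally uniformly. Its horizontal propagator $H^\varepsilon$ from $x'$ to $x$ therefore satisfies
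\[
\partial_tH^\varepsilon=\mathsf T^\varepsilon(x)H^\varepsilon-H^\varepsilon\mathsf T^\varepsilon(x')+o(1).
\]
Along a subsequence, $u_x^\varepsilon(x,\cdot)\to u_x(x,\cdot)$ in $L^2_{loc}(dt)$ for almost every $x$. Passing to the limit at such $x,x'$ gives path independence.

Transport $e^{i\theta}g$ from time $0$ to time $t$. The result solves the $x$-equation. It equals $e^{i\theta}(e_2+o(1))$ along regular $x\to\infty$ for which $\int_0^t(|u|^2+|u_x|^2)(x,t')\,dt'\to0$. So it is $e^{i\theta}g$ at time $t$. The case of $f$ is symmetric.
\end{proof}

The Hermitian parts of $\mathsf X$ and $\mathsf T$ are $O(|y|(1+|k|+|u|))$. So $\Phi$ is unitary for real $\lambda$, and for bounded $u$ and $k$,
\begin{equation}\label{eq:crude}
\|\Phi(P,P')\|\le e^{C|y||P-P'|}.
\end{equation}
At a regular $x$ we have
\begin{equation}\label{eq:gt}
\begin{aligned}
\partial_tg_1&=(-4i\lambda^2+i|u|^2)g_1+(2\lambda u+iu_x)g_2,\\
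\partial_tg_2&=(-2\lambda\bar u+i\bar u_x)g_1-i|u|^2g_2 .
\end{aligned}
\end{equation}

\subsection{Two tools from complex analysis}

The first is a case of the Levinson--Sj\"oberg theorem. We recall Domar's proof \cite{Dom}.

\begin{lemma}\label{lem:domar}
Let $J,J'$ be compact intervals with $J$ in the interior of $J'$. Let $w$ be continuous on $J'+i[0,h+1]$, subharmonic inside, and zero on $J'$. If $w\le C_0y^{-3}$, then $w\le Cy$ on $J+i(0,h]$, with $C=C(J,J',h,C_0)$.
\end{lemma}

\begin{proof}
Extend $w^+$ by zero below the real axis; it stays subharmonic. Suppose $w^+(\lambda)=H$. The set $\{w^+>H/2\}$ lies in a strip of width $(2C_0/H)^{1/3}$. For a suitable $C_1$, it covers at most a quarter of the disc of radius $C_1H^{-1/3}$ about $\lambda$. By the sub-mean value inequality, $w^+\ge2H$ somewhere in this disc.

Iterating, we find that $w^+$ is unbounded within distance $CH^{-1/3}$ of $\lambda$, unless we reach the boundary of the domain. Hence $w\le C$ on an intermediate rectangle. Now compare $w$ with the harmonic measure of the three upper sides of that rectangle.
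\end{proof}

For the second tool, let $F$ be bounded and holomorphic on a half-plane $\{\im z>p\}$, with values in $\C$ or $\C^2$. Its \emph{type} is
\[
\tau(F)=\sup\{c\ge0:\ e^{-icz}F\text{ is bounded}\}.
\]
It does not change when $p$ is increased. We use four classical properties.
\begin{itemize}
\item[(T1)] $|F(z)|\le\|F\|_\infty e^{-\tau(F)(\im z-p)}$. So $\tau(F)<\infty$ unless $F\equiv0$, and the condition $\tau\ge c$ passes to bounded pointwise limits.
\item[(T2)] $\tau(FG)=\tau(F)+\tau(G)$ for scalar $F$ and $G$.
\item[(T3)] $\tau(dF/dz)\ge\tau(F)$ on any smaller half-plane.
\item[(T4)] If $e^{-icz}F$ is bounded on one non-horizontal ray, then $\tau(F)\ge c$.
\end{itemize}
Property (T1) is the maximum principle for bounded functions. Property (T2) holds because $\tau$ is the point mass at infinity in the canonical factorization. Property (T3) is Cauchy's estimate. Property (T4) is the Phragm\'en--Lindel\"of theorem in the two sectors cut out by the ray.

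\section{Overview of the proofs of Theorems \ref{thm:main} and \ref{thm:det} and some reductions}\label{sec:overview}

\subsection{Main technical reductions}

Probability is needed only for \eqref{eq:main}. The rest of the proof applies to a deterministic class of functions. We call $u\in C([0,\infty);H^1)$ an \emph{exterior solution} if it is bounded in $H^1$, solves \eqref{eq:nls} for $|x|>L$, and satisfies for every $R$
\begin{equation}\label{eq:ext}
\int_0^\infty\|u(t)\|_{H^1(-R,R)}^2\,dt<\infty,\qquad \lim_{t\to\infty}\|u(t)\|_{L^\infty(-R,R)}=0 .
\end{equation}

Given \eqref{eq:main}, almost every path of \eqref{eq:snls} is an exterior solution. Only the limit in \eqref{eq:ext} needs checking. The identity $\partial_t|u|^2=-2\partial_x\im(\bar uu_x)$ holds pathwise. So for $\chi\in C_c^\infty$, the function $t\mapsto\|\chi u(t)\|_2^2$ is Lipschitz. It is also integrable, hence tends to zero. Interpolation with the $H^1$ bound gives the claim.

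\begin{proposition}\label{prop:rigid}
Let $u$ be an exterior solution, or an $H^1$ solution of \eqref{eq:nls} on the whole line.
\begin{enumerate}
\item As $t\to\infty$, $a_{u(t)}$ converges locally uniformly to some $a_\infty\not\equiv0$.
\item Suppose that $t_n\to\infty$, that $x_n/t_n\to v\in[-\infty,\infty]$, and that $u(t_n,\cdot+x_n)\to\phi\ne0$ locally uniformly. Then $v$ is finite and $\phi$ is a cluster of velocity $v$. Its eigenvalues are simple, except possibly when $u$ is an exterior solution and $v=0$.
\end{enumerate}
\end{proposition}

\subsection{Proof of the theorems assuming \eqref{eq:main} and Proposition \ref{prop:rigid}}

Let $u$ be as in Proposition~\ref{prop:rigid}, and let $t_n\to\infty$. We apply the profile decomposition for bounded sequences in $H^1(\R)$ \cite{HK}. Along a subsequence,
\[
u(t_n)=\sum_{i\le N}Q_i(\cdot-x_n^i)+r_n^N,\qquad \varepsilon_N:=\limsup_n\|r_n^N\|_\infty\to0\quad(N\to\infty).
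\]
Here $|x_n^i-x_n^j|\to\infty$ for $i\ne j$, $u(t_n,\cdot+x_n^i)\to Q_i$ locally uniformly, and $\sum\|Q_i\|_2^2\le M$. We discard zero profiles and assume that each $x_n^i/t_n$ converges in $[-\infty,\infty]$.

By Proposition~\ref{prop:rigid}, each $Q_i$ is a cluster with the required velocity and multiplicities. For an exterior solution, \eqref{eq:ext} forces $|x_n^i|\to\infty$. Lemma~\ref{lem:darboux} gives $\sum\|Q_i\|_\infty\le M/2$, so \eqref{eq:res} holds.

It remains to see that the families $\Lambda(Q_i)$ partition the zeros of $a_\infty$. Fix $N$. By \eqref{eq:rankone}, we can choose $R_n\to\infty$ so slowly that the intervals $[x_n^i-R_n,x_n^i+R_n]$, $i\le N$, are disjoint and
\[
A_{u(t_n)}(x_n^i+R_n,x_n^i-R_n)\to a_{Q_i}e_1e_1^T
\]
locally uniformly in $\lambda$. Let $q_n^0,\dots,q_n^N$ be the restrictions of $u(t_n)$ to the complementary intervals, extended by zero. Multiplying the solution operators along the line, we get
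\[
a_{u(t_n)}=\prod_{i=1}^Na_{Q_i}\prod_{j=0}^Na_{q_n^j}+o(1).
\]
We have $\limsup_n\|q_n^j\|_\infty\le\varepsilon_N$. By \eqref{eq:nozero} and Hurwitz's theorem, $a_\infty$ and $\prod_{i\le N}a_{Q_i}$ have the same zeros in $\{y>\varepsilon_N\}$, with multiplicity. Let $N\to\infty$. On the whole line $a_\infty=a_{u_0}$, so both theorems follow. \qed

\section{Main estimates for the stochastic model: proof of \eqref{eq:main}}\label{sec:stoch}

In this section, $C$ depends only on $V$ and on an upper bound for $\|u_0\|_{H^1}$. Constants written $C_K$ may also depend on a large parameter $K$. By continuous dependence and Fatou's lemma, we may assume $u_0\in\bigcap_mH^m$. After a translation we may assume $V'(0)\ne0$.

Fix $T<\infty$, put $\zeta(x)=\sech(2Kx)$, and define the finite quantities
\[
D=\E\int_0^T\|V'u\|_2^2\,dt,\qquad Z=\E\int_0^T\|\zeta u\|_2^2\,dt,\qquad Y=\E\int_0^T\|\zeta u_x\|_2^2\,dt .
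\]
We first bound $Y+Z$ by $1+D$. We then bound $D$ by a constant plus a small multiple of $Y+Z$.

\subsection{Energy and virial identities}

Let $p=\im(\bar uu_x)$ and $\mathcal E=\int(|u_x|^2-|u|^4)$. Formula \eqref{eq:ito} gives
\begin{align}
d\mathcal E&=\|V'u\|_2^2\,dt-2\Big(\int V'p\Big)dB_t,\label{eq:energy}\\
d\int wp&=\int\Big(w'(2|u_x|^2-|u|^4)-\tfrac12w'''|u|^2\Big)dt-\Big(\int wV'|u|^2\Big)dB_t .\label{eq:virial}
\end{align}
Since $\mathcal E\ge\frac12\|u_x\|_2^2-C$, the first identity yields $\E\|u_x(T)\|_2^2\le C(1+D)$.

In the second identity take $w(x)=\int_{-\infty}^x\chi^2$, and use
\[
\int\chi^2|u|^4\le M\|\chi u\|_\infty^2\le M\|\chi u\|_2\|(\chi u)_x\|_2 .
\]
We obtain
\begin{equation}\label{eq:ls}
\E\int_0^T\|\chi u_x\|_2^2\le C\|\chi\|_2^2(1+D)+C\,\E\int_0^T\!\!\int(\chi^2+\chi'^2+|\chi\chi''|)|u|^2 .
\end{equation}
The choice $\chi=\zeta$ gives
\begin{equation}\label{eq:Y}
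Y\le C(1+D)+CK^2Z .
\end{equation}
Next take a cutoff $\chi$ which equals one near $0$ and is compactly supported in $\{V'\ne0\}$. The right side of \eqref{eq:ls} is then at most $C(1+D)$. So for large $K$ there is $x_*$ with $|x_*|\le1/K$ and
\begin{equation}\label{eq:S}
S:=\E\int_0^T(|u|^2+|u_x|^2)(x_*,t)\,dt\le C_K(1+D).
\end{equation}
Note that $\zeta$ is comparable to $e^{-2K|x-x_*|}$, with absolute constants.

\subsection{An observability estimate}

\begin{lemma}\label{lem:obs}
If $K$ is large enough, independently of $T$, then $Y+Z\le C_K(1+D)$.
\end{lemma}

\begin{proof}
We estimate $h=e^{-2K(x-x_*)}u\,\mathbf 1_{x>x_*}$ through the Jost solution $g_1(x_*)$.

\emph{Step 1: from $g_1$ to $u$.} Let $\lambda=k+iK$ with $K\ge4M$. By \eqref{eq:jost} and \eqref{eq:entries}, the ratio $m=g_1/g_2$ satisfies $|m|\le2|g_1|\le2\tilde u$. It solves $m'=-2i\lambda m+u+\bar um^2$. So $n(x)=e^{2i\lambda(x-x_*)}m(x)$ solves
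\[
n(x)=n^0(x)-\int_x^\infty\bar u\,m\,n\,dr,\qquad n^0(x)=-\int_x^\infty e^{2i\lambda(r-x_*)}u(r)\,dr .
\]
The kernel $\bar um$ is bounded by $2|u|\tilde u$, which does not depend on $k$ and has integral at most $2M/K$. By Plancherel, $\|n^0(x)\|_{L^2_k}\le\sqrt\pi\|h\|_2$ for $x\ge x_*$, with equality at $x_*$. The Neumann series in $L_x^\infty L_k^2$ gives
\[
\|m(x_*)-n^0(x_*)\|_{L_k^2}\le CK^{-1}\|h\|_2 .
\]
For $|k|>K^2$ we integrate by parts:
\[
2i\lambda\,n^0(x_*)=u(x_*)+\int_{x_*}^\infty e^{2i\lambda(r-x_*)}u_x(r)\,dr .
\]
Combining the two ranges of $k$, we find for large $K$ that
\begin{equation}\label{eq:planch}
\|h\|_2^2\le C\int_{|k|\le K^2}|g_1(x_*;k+iK)|^2\,dk+C|u(x_*)|^2+CK^{-4}\|\zeta u_x\|_2^2 .
\end{equation}

\emph{Step 2: the effect of the noise on $g_1$.} We claim that for $|y-K|\le1$,
\begin{equation}\label{eq:noise}
|\partial_sg_1(x_*)|+|\partial_s^2g_1(x_*)|\le C\|\zeta u\|_2 .
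\end{equation}
For complex $|s|\le1$, let $A^s$ be the solution operator of \eqref{eq:zs} with $(q,\bar q)$ replaced by $(e^{-isV}u,e^{isV}\bar u)$. Since $\|u\|_{L^1(-L,L)}\le C$, Gronwall's inequality gives $\|A^s(x,x')\|\le C$ for $-L\le x'\le x\le L$. By \eqref{eq:duh},
\[
|A_{12}^s(L,x_*)|+|A_{22}^s(L,x_*)-e^{2i\lambda(L-x_*)}|\le C\int_{x_*}^Le^{-2y(r-x_*)}|u|\,dr\le C\|\zeta u\|_2 .
\]
By \eqref{eq:move}, the value of $g_1(x_*)$ for the potential $e^{-isV}u$ is
\[
A_{22}^s(L,x_*)\,g_1(L)-A_{12}^s(L,x_*)\,g_2(L),
\]
and $g(L)$ does not depend on $s$. Cauchy's estimates in $s$ prove \eqref{eq:noise}.

\emph{Step 3: time integrability of $g_1$.} For $y$ large compared with $M$, the Volterra series for $g$ and $a$ converge geometrically. These functionals are thus analytic in $(u,\bar u)$, and \eqref{eq:ito} applies with the drift given by \eqref{eq:gt}. Put
\[
N(\lambda)^2=\E\int_0^T|g_1(x_*,t;\lambda)|^2\,dt .
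\]
Apply It\^o's formula to $|g_1|^2\le1$, and note that $\re(-4i\lambda^2)=8ky$. For $|y-K|\le1$ and $0<|k|\le K^2$, we get
\[
16|k|yN^2\le1+N(C_KS^{1/2}+CZ^{1/2})+CZ .
\]
Hence
\begin{equation}\label{eq:N}
N^2\le C\frac{1+Z}{|k|K}+\frac{C_KS+CZ}{k^2K^2}.
\end{equation}

This bound degenerates at $k=0$. However, $N$ is the norm of a holomorphic function with values in $L^2_{\omega,t}$. Multiply that function by $1+(\lambda-iK)^2$, whose modulus on the circle $|\lambda-iK|=1$ is $2|k|$. The maximum principle and \eqref{eq:N} give $N^2\le C_K(1+S)+CZ/K$ for $|\lambda-iK|\le\frac12$. Using \eqref{eq:N} for the other values of $k$, we obtain
\[
\int_{|k|\le K^2}N(k+iK)^2\,dk\le C_K(1+S)+C\frac{\log K}KZ .
\]

\emph{Step 4: conclusion.} Insert this in \eqref{eq:planch}, and treat the half-line $x<x_*$ by reflection. With \eqref{eq:Y} and \eqref{eq:S} we arrive at
\[
Z\le C_K(1+D)+C\Big(\frac{\log K}K+\frac1{K^2}\Big)Z .
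\]
For large $K$ the last term is absorbed. Then \eqref{eq:Y} bounds $Y$.
\end{proof}

We now fix such a $K$ and let $C$ depend on it.

\subsection{The drift of the conserved quantity}

\begin{lemma}\label{lem:drift}
Put $\|u\|_\zeta=\|\zeta u\|_2+\|\zeta u_x\|_2$. For $y\ge2K$,
\[
\Big|\partial_s^2a_u(iy)-\frac{\|V'u\|_2^2}{4y^3}\Big|\le\frac C{y^4}\|u\|_\zeta^2 .
\]
\end{lemma}

\begin{proof}
In \eqref{eq:zs} with $q=e^{-isV}u$, take $e^{-isV}F_2$ as the new second component. This restores the potential $u$ and replaces $2i\lambda$ by $2i\lambda-isV'$. Expanding to second order in $s$,
\begin{equation}\label{eq:second}
\partial_s^2a=2\iint_{x'<x}V'(x)g_1(x)\,A_{22}(x,x')\,V'(x')f_2(x')\,dx'\,dx .
\end{equation}

Since $\zeta(x)\le\zeta(x')e^{2K|x-x'|}$, Young's inequality gives $\|\zeta\tilde q\|_2\le Cy^{-1}\|\zeta q\|_2$ for every $q$. We use \eqref{eq:duh}, the bound $|f_1-1|+|g_2-1|\le2M/y$, and one integration by parts. They give
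\begin{equation}\label{eq:approx}
\Big\|\zeta\Big(g_1+\frac u{2y}\Big)\Big\|_2+\Big\|\zeta\Big(f_2+\frac{\bar u}{2y}\Big)\Big\|_2\le\frac C{y^2}\|u\|_\zeta .
\end{equation}

By \eqref{eq:entries}, replacing $A_{22}$ by $e^{-2y(x-x')}$ in \eqref{eq:second} costs at most
\[
C\|\tilde u\|_{L^2(-L,L)}^4\le Cy^{-4}\|u\|_\zeta^2 .
\]
The new kernel has norm at most $1/(2y)$ on $L^2$. So by \eqref{eq:approx} we may replace $g_1$ and $f_2$ by $-u/(2y)$ and $-\bar u/(2y)$, at the same cost. With $\psi=V'u$, what remains is
\[
\frac1{2y^2}\iint_{x'<x}\psi(x)e^{-2y(x-x')}\bar\psi(x')\,dx'\,dx=\frac{\|\psi\|_2^2}{4y^3}+O\big(y^{-4}\|\psi\|_2\|\psi'\|_2\big).\qedhere
\]
\end{proof}

\subsection{End of the proof of \eqref{eq:main}}

The quantity $a_u(iy)$ is conserved by \eqref{eq:nls} and bounded by one. Its first variation $\partial_sa=i\int V'g_1f_2$ is bounded too. Taking expectations in \eqref{eq:ito}, we get $|\E\int_0^T\partial_s^2a\,dt|\le4$. Lemmas~\ref{lem:drift} and~\ref{lem:obs} then give
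\[
D\le16y^3+\frac Cy(Y+Z)\le16y^3+\frac Cy(1+D).
\]
Choose $y$ large. Then $D\le C$, and hence $Y+Z\le C$, uniformly in $T$. This bounds the second term of \eqref{eq:main}.

The martingale in \eqref{eq:energy} has expected quadratic variation at most $CY$. Doob's inequality gives $\E\sup_t\mathcal E\le C$, which bounds the first term. \qed

\section{Properties of the exterior model}\label{sec:ext}

From now on the argument is deterministic, and $u$ is as in Proposition~\ref{prop:rigid}. For an exterior solution, \eqref{eq:ext} allows us to fix a regular $x_0>L$ with
\begin{equation}\label{eq:traces}
\int_0^\infty(|u|^2+|u_x|^2)(x_0,t)\,dt<\infty .
\end{equation}
We then work in the region $\mathcal R=\{x\ge x_0,\ t\ge0\}$. For a solution on the whole line we put $\mathcal R=\R\times[0,\infty)$. For $P,P'\in\mathcal R$ we write $\vartheta=\theta(P)-\theta(P')$.

\subsection{A uniform bound for the propagator}

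When $u=0$ we have $\|\Phi\|=e^{|\im\vartheta|}$. The next lemma shows that the same bound holds at every distance, up to a factor which tends to one at the real axis. The only condition is that $P-P'$ avoids the group velocity $-4k$.

\begin{lemma}\label{lem:prop}
Let $J$ be a compact interval and let $h,\delta>0$. Suppose that $P-P'=(X,T)$ satisfies
\begin{equation}\label{eq:transv}
|X+4kT|\ge\delta|P-P'|\qquad\text{for all }k\in J .
\end{equation}
Then $\|\Phi(P,P')\|\le e^{|\im\vartheta|+Cy}$ on $J+i(0,h]$. The constant $C$ depends only on $J$, $h$, $\delta$ and $\sup_t\|u(t)\|_{H^1}$.
\end{lemma}

\begin{proof}
Condition \eqref{eq:transv} holds with $\delta/2$ for $k$ within $\delta/8$ of $J$. Since $\|\Phi^{-1}\|=\|\Phi\|$, we may assume $\im\vartheta>0$ for such $k$ and $y>0$. The function
\[
w=\log\|\Phi(P,P')\|-\im\vartheta
\]
is subharmonic and vanishes on $\R$. By Lemma~\ref{lem:domar}, it is enough to prove $w(\lambda_0)\le Cy_0^{-3}$ when $\re\lambda_0$ is within $\delta/16$ of $J$ and $y_0=\im\lambda_0\in(0,h+1]$.

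If $|P-P'|\le1/y_0$, this follows from \eqref{eq:crude}. Otherwise divide the segment by equally spaced points $P'=P_0,\dots,P_N=P$, with spacing between $1/y_0$ and $2/y_0$. Let $\Delta$ be the disc of centre $\lambda_0$ and radius $c_1y_0$, with $c_1=c_1(\delta,h)$ small. For $\lambda\in\Delta$ put
\[
\theta_j=\im\theta(P_j),\qquad G_j=-\log|g(P_j)|\ge0,\qquad n_j=e^{-\theta_j-G_j}.
\]
Then $\theta_{j+1}-\theta_j\ge c:=\delta/4$, and $\|\Phi(P_{j+1},P_j)\|\le C$ by \eqref{eq:crude}.

The transported vector $e^{i\theta}g$ has length $n_j$ at $P_j$. Complete its direction to an orthonormal basis of determinant one. In these bases,
\[
\Phi(P_{j+1},P_j)=\begin{pmatrix}n_{j+1}/n_j&b_j\\0&n_j/n_{j+1}\end{pmatrix},
\]
and all the entries are bounded by $C$. The product of these matrices has diagonal entries $n_N/n_0$ and $n_0/n_N$. Its upper entry is $\sum_jb_jn_0n_N/(n_jn_{j+1})$. Therefore
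\[
\|\Phi(P,P')\|\le C\sum_{j=0}^N\frac{n_0n_N}{n_j^2}\le Ce^{\theta_N-\theta_0}\sum_{j=0}^Ne^{2G_j-2c(N-j)}.
\]
It follows that on $\Delta$,
\[
w\le C+\max_j\big(2G_j-c(N-j)\big)\le C+C\sum_{j=0}^N\frac{G_j^3}{(1+N-j)^2}.
\]
If $t_j$ is the time coordinate of $P_j$, then $G_j\le-\log|a_{u(t_j)}|$ by \eqref{eq:jost}. Average over $\Delta$ and use \eqref{eq:L3}. Since $w$ is subharmonic, we get $w(\lambda_0)\le Cy_0^{-3}$.
\end{proof}

\subsection{The Jost solution on the boundary}

\begin{lemma}\label{lem:bdry}
Let $u$ be an exterior solution. Then $g(x_0,t)\to a^+e_2$ locally uniformly in $\C_+$ as $t\to\infty$, for some holomorphic $a^+\not\equiv0$. Moreover, for $k>0$,
\begin{equation}\label{eq:mono}
|g(x_0,t)|^2\ge|g(x_0,0)|^2\exp\Big(-\frac yk\int_0^\infty|u(x_0,t')|^2\,dt'\Big).
\end{equation}
\end{lemma}

\begin{proof}
Fix $\lambda$ with $k\ne0$. By \eqref{eq:gt},
\[
\partial_t|g_1|^2=16ky|g_1|^2+O\big((|u|+|u_x|)|g_1|\big).
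\]
Since $|g_1|\le1$, integration in time and \eqref{eq:traces} give $g_1\in L^2_t$. Then $\partial_t|g_1|^2$ and $\partial_tg_2$ are integrable. So $g_1\to0$ and $g_2$ converges. Vitali's theorem extends the convergence to all of $\C_+$, and $|a^+-1|\le M/y$ by \eqref{eq:jost}.

In the derivative of $|g|^2$, the terms containing $u_x$ cancel. For $k>0$ we find
\[
\partial_t|g|^2=16ky|g_1|^2-8y\im(u\bar g_1g_2)\ge-\frac yk|u|^2|g|^2 ,
\]
which gives \eqref{eq:mono}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigid}(1)]
On the whole line $a_{u(t)}$ is constant. For an exterior solution, reflection gives a point $x_0'<-L$ with $f(x_0',t)\to a^-e_1$ and $a^-\not\equiv0$. By \eqref{eq:ext}, $A_{11}(x_0,x_0')\to1$. Hence
\[
a_{u(t)}=\det\big(A(x_0,x_0')f(x_0'),\,g(x_0)\big)\to a^-a^+ .\qedhere
\]
\end{proof}

\subsection{A second solution of the Lax pair}

For an exterior solution, $e^{-i\theta}f$ is not transported by $\Phi$, because $f$ depends on the values of $u$ in the noisy region. We construct a substitute. Put $\mathcal O=\{k<0,\ y>0\}$ for an exterior solution, and $\mathcal O=\C_+$ on the whole line.

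\begin{lemma}\label{lem:second}
There is a function $f^\sharp(P)$, $P\in\mathcal R$, holomorphic in $\lambda\in\mathcal O$, with the following properties.
\begin{enumerate}
\item $\Phi$ transports $e^{-i\theta}f^\sharp$, and $a^\sharp=\det(f^\sharp,g)$ is independent of $P$ and not identically zero.
\item On each set $J+i(0,h]\subset\mathcal O$ with $J$ compact, $|f^\sharp(P)|\le e^{Cy}$ uniformly in $P$.
\item There are points $P_j\in\mathcal R$ with $\liminf_j|f^\sharp(P_j)|\ge1$ throughout $\mathcal O$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the whole line take $f^\sharp=f$ and $P_j=(-j,0)$.

For an exterior solution let $P_j=(x_0,j)$ and
\[
f^j(P)=e^{i\theta(P)-i\theta(P_j)}\Phi(P,P_j)e_1 .
\]
Let $P=(x_0,t)$ with $t\le j$. Then $\im(\theta(P)-\theta(P_j))\ge0$ in $\mathcal O$, so Lemma~\ref{lem:prop} gives $|f^j(P)|\le e^{Cy}$. The bound extends to $x\ge x_0$ because $\|A(x,x_0)\|\le1$.

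By Montel's theorem, a subsequence of $f^j$ converges at one point $P$, and hence at all of them. Call the limit $f^\sharp$. Since $\det(f^j,g)=g_2(P_j)$, we have $a^\sharp=a^+$. Finally $|a^+|\le|f^\sharp(P_j)||g(P_j)|$ and $|g(P_j)|\to|a^+|$. This gives (3) off the zeros of $a^+$, and then everywhere by equicontinuity.
\end{proof}

The function $g$ also has property (3), in all of $\C_+$, with the points $(j,0)$.

\section{On the asymptotic profiles: proof of Proposition \ref{prop:rigid}(2)}\label{sec:profiles}

For an exterior solution, \eqref{eq:ext} and $\phi\ne0$ imply $|x_n|\to\infty$. After passing to a subsequence and reflecting, we may assume $x_n\to+\infty$ in that case. Put $k_*=-v/4\in[-\infty,\infty]$. Thus $k_*\le0$ for an exterior solution.

Let $A_n^R=A_{u(t_n)}(x_n+R,x_n-R)$. By \eqref{eq:rankone},
\begin{equation}\label{eq:across}
\lim_{R\to\infty}\lim_{n\to\infty}\|A_n^R\|=|a_\phi| .
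\end{equation}

\subsection{The profile has a single velocity}

We claim that for every compact interval $J$ with $k_*\notin J$, and every $h>0$,
\begin{equation}\label{eq:lower}
|a_\phi|\ge e^{-Cy}\qquad\text{on }J+i(0,h].
\end{equation}
Fix $P'\in\mathcal R$ and $R>0$, and let $P_n^\pm=(x_n\pm R,t_n)$. For large $n$ the pairs $(P_n^\pm,P')$ satisfy \eqref{eq:transv}, with $\delta$ depending only on $J$ and $k_*$. So the constants below are independent of $P'$ and $R$.

Suppose $J\subset(k_*,\infty)$. Then $\im\vartheta>0$, and $g(P')=e^{i\vartheta}\Phi(P',P_n^-)g(P_n^-)$. Lemma~\ref{lem:prop} and \eqref{eq:move} give
\[
|g(P')|\le e^{Cy}|g(P_n^-)|\le e^{Cy}\|A_n^R\| .
\]

Suppose $J\subset(-\infty,k_*)$. Then $\im\vartheta<0$ and $J+i(0,h]\subset\mathcal O$. Now $f^\sharp(P')=e^{-i\vartheta}\Phi(P',P_n^+)f^\sharp(P_n^+)$, so
\[
|f^\sharp(P')|\le e^{Cy}|A_n^Rf^\sharp(P_n^-)|\le e^{Cy}\|A_n^R\| .
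\]

In both cases let $n\to\infty$ and then $R\to\infty$. Finally let $P'$ run through the points in property (3) of Lemma~\ref{lem:second}. This proves \eqref{eq:lower}.

By \eqref{eq:lower} and \eqref{eq:trace}, all eigenvalues of $\phi$ have real part $k_*$, and $\mu_\phi$ is supported in $\{k_*\}$. If $k_*$ were infinite, $\phi$ would have zero mass. So $k_*$ is finite, and it remains to exclude a point mass at $k_*$.

\subsection{Reduction to a statement about types}

Introduce the variable $z=-1/(\lambda-k_*)$, so that $\im z=y/|\lambda-k_*|^2$. A half-plane $\{\im z>p\}$ with $p$ large corresponds to a small disc tangent to $\R$ at $k_*$. Entire functions of $\lambda$ are bounded there. All types below are taken in the variable $z$. By \eqref{eq:trace},
\[
\tau(a_\phi)\ge\tfrac12\mu_\phi(\{k_*\}),
\]
so we have to show that $\tau(a_\phi)=0$.

The values of $g$ at two points of $\mathcal R$ differ by a matrix which is entire in $\lambda$ and has an entire inverse. Thus $\tau(g(P))$ does not depend on $P$. If it were positive, (T1) would give a bound on $g(P)$, uniform in $P$, which contradicts $|g(j,0)|\to1$. The same argument applies to the Jost solutions of $\phi$. It also applies to $f^\sharp$ whenever the disc lies in $\mathcal O$. Hence
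\begin{equation}\label{eq:typezero}
\tau(g(P))=\tau(f^\sharp(P))=\tau(f_\phi(0))=\tau(g_\phi(0))=0 .
\end{equation}

\subsection{Exterior solutions at velocity zero}

Let $u$ be an exterior solution and $k_*=0$. By \eqref{eq:move},
\[
|g(x_0,t_n)|\le|g(P_n^-)|\le\|A_n^R\| .
\]
So \eqref{eq:mono}, \eqref{eq:traces} and \eqref{eq:across} give
\[
|g(x_0,0)|\le C|a_\phi|\qquad\text{on the ray }k=y .
\]
In the variable $z$ this is again a non-horizontal ray. By (T1) and (T4), $\tau(a_\phi)\le\tau(g(x_0,0))=0$.

\subsection{The remaining cases}

Now $u$ is a solution on the whole line, or $k_*<0$. In both cases a half-disc centred at $k_*$ lies in $\mathcal O$. Put $P_n=(x_n,t_n)$.

By Montel's theorem, $f^\sharp(x_n+\cdot,t_n)$ and $g(x_n+\cdot,t_n)$ converge along a subsequence. The limits solve the equations of $f_\phi$ and $g_\phi$, and are bounded on $\R$. Hence, locally uniformly in $\mathcal O$,
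\begin{equation}\label{eq:factor}
f^\sharp(P_n)\to\alpha f_\phi(0),\qquad g(P_n)\to\beta g_\phi(0),\qquad a^\sharp=\alpha\beta\,a_\phi .
\end{equation}
The scalar functions $\alpha,\beta$ are holomorphic, bounded near $k_*$, and not identically zero.

Fix $P'\in\mathcal R$, a vector $e\in\C^2$, and a linear form $\ell$ on $\C^2$. For a $\C^2$-valued function of type zero, the linear forms which give it positive type lie in a proper subspace. So by \eqref{eq:typezero}, for generic $e$ and $\ell$ the four functions
\begin{equation}\label{eq:four}
\det(e,g(P')),\qquad\det(f^\sharp(P'),e),\qquad\ell(f_\phi(0)),\qquad\ell(g_\phi(0))
\end{equation}
have type zero. Put $\vartheta_n=\theta(P_n)-\theta(P')$ and
\[
F_n=\det(e,g(P'))\,\ell(f^\sharp(P_n)),\qquad G_n=\det(f^\sharp(P'),e)\,\ell(g(P_n)).
\]
These functions are uniformly bounded near $k_*$. By \eqref{eq:factor} and (T2), their limits $F,G$ satisfy $\tau(F)=\tau(\alpha)$ and $\tau(G)=\tau(\beta)$.

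Cramer's rule gives $a^\sharp e=\det(e,g)f^\sharp+\det(f^\sharp,e)g$ at $P'$. Transporting this identity to $P_n$, we get
\[
H_n:=F_n+e^{2i\vartheta_n}G_n=a^\sharp\,e^{i\vartheta_n}\ell\big(\Phi(P_n,P')e\big).
\]
The right side is $a^\sharp$ times an entire function of $\lambda$, so $\tau(H_n)\ge\tau(a^\sharp)$.

We cannot pass to the limit yet, because $e^{2i\vartheta_n}$ is not uniformly bounded. We eliminate it with a Wronskian. With primes denoting $d/dz$,
\begin{align*}
W_n&:=H_n(G_n'+2i\vartheta_n'G_n)-H_n'G_n\\
&\phantom{:}=F_nG_n'-F_n'G_n+2i\vartheta_n'F_nG_n .
\end{align*}
The first line and (T3) show that $\tau(W_n)\ge\tau(a^\sharp)$.

In the second line, $F_n,G_n$ and their derivatives are uniformly bounded on a slightly smaller half-plane. Also, uniformly there,
\[
\frac{\vartheta_n'}{t_n}\to4(\lambda-k_*)\frac{d\lambda}{dz}=-\frac4{z^3}.
\]
So $W_n/t_n$ is uniformly bounded and converges to $-8iz^{-3}FG$. By (T1), (T2) and \eqref{eq:factor},
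\[
\tau(\alpha)+\tau(\beta)=\tau(z^{-3}FG)\ge\tau(a^\sharp)=\tau(\alpha)+\tau(\beta)+\tau(a_\phi).
\]
All terms are finite, so $\tau(a_\phi)=0$. Thus $\mu_\phi=0$ in every case, and $\phi$ is a cluster of velocity $v$.

The same computation gives simplicity. Let $\lambda_*$ be an eigenvalue of $\phi$. It lies in $\mathcal O$, and we write $\nu$ for the order of vanishing there. The Jost solutions never vanish, and $f^\sharp(P';\lambda_*)\ne0$ by properties (1) and (3) of Lemma~\ref{lem:second}. So for generic $e$ and $\ell$ the functions \eqref{eq:four} do not vanish at $\lambda_*$.

The first formula for $W_n$ gives $\nu(W_n)\ge\nu(a^\sharp)-1$. The convergence of $W_n/t_n$ holds locally uniformly in all of $\mathcal O$, so $\nu(\alpha)+\nu(\beta)\ge\nu(a^\sharp)-1$. By \eqref{eq:factor}, $\nu(a_\phi)\le1$. This completes the proof of Proposition~\ref{prop:rigid}, and of Theorems~\ref{thm:main} and~\ref{thm:det}. \qed

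\begin{remark}\label{rem:survive}
The spectrum in Theorem~\ref{thm:main} need not be empty. Let $q\in H^1$ have an eigenvalue $\lambda_1$ with $\re\lambda_1<0$, and take $u_0=q(\cdot-X)$. Lemma~\ref{lem:prop} on the line $x=L+1$ gives
\[
|a_{u(t)}(\lambda_1)|\le|g(L+1,t;\lambda_1)|\le C|g_q(L+1-X;\lambda_1)| .
\]
The last factor tends to $|a_q(\lambda_1)|=0$ as $X\to\infty$. The constant depends on the path only through $\sup_t\|u\|_{H^1}$, which is bounded in probability, uniformly in $X$, by \eqref{eq:main}. By \eqref{eq:jost} and the theorems of Montel and Hurwitz, $\Lambda$ meets any given neighbourhood of $\lambda_1$ with probability tending to one.
\end{remark}

\end{document}
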